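# The ruled residue theorem for all curves, and sums of squares over hereditarily pythagorean fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an arbitrary valuation has at most $g+1$ extensions to the function field of a curve of genus $g$ whose residue field extension is transcendental and not ruled. There is no hypothesis on the value group, the characteristic, the residue field or the defect. The bound is sharp and was predicted by Becher and Grimm. We also prove a conjecture of Becher, Daans, Grimm, Manzano-Flores and Zaninelli: over a hereditarily pythagorean field $K$, function fields of curves have Pythagoras number at most $3$, and $K(X_1,X_2)$ has Pythagoras number $4$. Finally, for such $K$, every sum of squares in $K(X_1,\dots,X_n)$ is a sum of $2^{n+1}$ squares.

## 1. Results

### Non-ruled residue fields

Let $(K,v)$ be a valued field with valuation ring $\mathcal O$, maximal ideal $\mathfrak m$ and residue field $k$. Let $F/K$ be a function field in one variable of genus $g$, with $K$ algebraically closed in $F$. Let $\Omega$ be the set of extensions $w$ of $v$ to $F$ whose residue field $Fw$ is transcendental over $k$. For $w\in\Omega$, the extension $Fw/k$ is a function field in one variable and $e_w=[wF:vK]$ is finite. A function field is *ruled* if it is rational over a finite extension of its base field.

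The following was known about the number of $w\in\Omega$ with $Fw/k$ not ruled.

* It is $0$ if $F/K$ is rational (Ohm [Oh]).
* The genus inequalities of Matignon and Green–Matignon–Pop [Ma, GMP] bound the number of residue fields of positive genus. They do not count nonsplit conics.
* It is at most $g+1$ if $vK=\mathbb Z$ and $k$ is perfect (Becher–Grimm [BGr]). Refinements for $vK=\mathbb Z$ and $\operatorname{char}k=0$ are in [GM].
* For arbitrary value groups and suitable residue characteristic, it is at most $1$ for conics [BGu], elliptic curves [BGM] and certain curves of Fermat type [Du].
* For arbitrary value groups, it is finite for curves $y^2=f(x)$ if $\operatorname{char}k=0$ or $\operatorname{char}k>\deg f$ (Gupta–Mishra [GuM]).

Becher and Grimm state the expectation that their bound holds for all valuations and all residue fields [BGr, §1]. We prove this in a stronger form.

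For a function field $L/\ell$ in one variable, let $r$ be the degree over $\ell$ of its constant field. Let $g_L$ be its genus, and let $I$ be its index, the least positive degree of a divisor over the constant field. Put
$$\chi(L/\ell)=r(1-g_L),\qquad \iota(L/\ell)=rI,\qquad \rho(L/\ell)=\iota-\chi=r(g_L-1+I).$$
Then $\rho\ge0$, with equality exactly when $L/\ell$ is ruled. For $w\in\Omega$, let $g_w$ be the genus of $Fw/k$. Put $\varepsilon_w=0$ if $Fw/k$ has index $1$, and $\varepsilon_w=1$ otherwise.

**Theorem A.** *For every valued field $(K,v)$ and every $F/K$ as above,*
$$\sum_{w\in\Omega}(g_w+\varepsilon_w)\le g+1\qquad\text{and}\qquad \sum_{w\in\Omega}e_w\,\rho(Fw/k)\le\rho(F/K).$$
*In particular, $Fw/k$ is non-ruled for at most $g+1$ valuations $w\in\Omega$, and for at most $g$ if $F/K$ has a divisor of degree one.*

Ohm's theorem is the case $\rho(F/K)=0$. The bound $g+1$ is attained by Manzano-Flores's curve $y^2=-\prod_{j=0}^g(x^2+\tau^{2j})$ over $\mathbb R((\tau))$ (see [BGr, §1]). Each of the Gauss valuations with respect to $x/\tau^j$ gives a nonsplit real conic.

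### Sums of squares

Becher and Grimm were led to this problem by sums of squares, where non-ruled residue fields are the local obstructions to being a sum of two squares. We also settle the question of how many squares are needed.

The *Pythagoras number* $p(L)$ of a field $L$ is the least $n$ such that every sum of squares in $L$ is a sum of $n$ squares. The *level* $s(L)$ is the least $n$ such that $-1$ is a sum of $n$ squares, and $L$ is *real* if there is no such $n$. A real field $K$ is *hereditarily pythagorean* if $p(L)=1$ for all finite real extensions $L/K$. By Becker [Be, Ch. III, Thm. 4], this is equivalent to $p(K(X))=2$.

For such $K$, the best known bounds were $p(F)\le5$ for function fields $F/K$ in one variable, and $p(K(X_1,X_2))\le8$ [BDGMZ, Thm. 1.6]. The same paper conjectures the bounds $3$ and $4$. These were known for iterated Laurent series fields over $\mathbb R$ [BGV].

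**Theorem B.** *Let $K$ be hereditarily pythagorean. Every function field $F/K$ in one variable has $p(F)\le3$, and $s(F)\le2$ if $F$ is nonreal. Moreover $p(K(X_1,X_2))=4$.*

The value $p(F)=3$ already occurs over $\mathbb R((\tau))$ (see [BGr, §1]).

**Theorem C.** *Let $K$ carry a henselian valuation whose residue field $k$ is real and satisfies $\operatorname{cd}_2k(\sqrt{-1})\le c$. Then every nonreal extension of $K$ of transcendence degree $d$ has level at most $2^{d+c}$, and*
$$p(K(X_1,\dots,X_n))\le2^{n+c}\qquad(n\ge1).$$
*For every hereditarily pythagorean field $K$, one has $p(K(X_1,\dots,X_n))\le2^{n+1}$.*

These bounds do not involve the value group. For $K=\mathbb R((\tau_1))\cdots((\tau_r))$ we obtain Pfister's bound $2^n$, whereas Benoist's theorem [Ben, Thm. 0.2] gives $2^{n+r-1}$. For a general hereditarily pythagorean field and $n\ge3$, I know of no earlier proof of finiteness. I do not know whether $2^{n+1}$ can be lowered to $2^n$ in that case.

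Theorem A is proved in §§2–3. Theorems B and C are proved in §§4–5, independently of Theorem A.

## 2. A dimension inequality for several valuations

In this section $v$ is henselian. Bars denote residues and $^h$ denotes henselization.

In the presence of defect, a finite-dimensional space of functions can lose dimension under reduction. Proposition 3 bounds this loss, with a separate weight for each valuation. For a single valuation it is a form of the comparison between vector space defect and henselian defect in [Ma, GMP].

**Lemma 1.** *Let $E=K(z)^h$, taken for the Gauss valuation. Every finite-dimensional $K$-subspace $U\subset E$ has a basis in the valuation ring $\mathcal O_E$ whose residues in $k(z)$ are linearly independent over $k$.*

*Proof.* The ring $\mathcal O_E$ is the henselization of the normal domain $\mathcal O[z]$ at the prime $\mathfrak m[z]$. Hence there is a subring $R\subset\mathcal O_E$, étale over $\mathcal O[z]$ and containing a basis of $U$, with the following properties: $R/\mathfrak mR=k[z,1/h]$ for some $0\ne h\in k[z]$, and $\mathcal O_E$ is the henselization of $R_{\mathfrak mR}$.

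Choose a monic $\psi\in\mathcal O[z]$ with $\bar\psi$ irreducible and prime to $h$. Let $R'$ be the localization of $R$ at the maximal ideal $(\mathfrak m,\psi)$. Then $R'/\mathfrak mR'=k[z]_{(\bar\psi)}$.

We claim that $R'\cap c\mathcal O_E=cR'$ for $0\neq c\in\mathcal O$. Let $y$ lie in the left side. By faithful flatness of henselization, $sy=cy'$ with $s,y'\in R'$ and $s\notin\mathfrak mR'$. The local ring $R'$ is flat and essentially of finite presentation over $\mathcal O$, and $s$ is a nonzerodivisor modulo $\mathfrak m$. Therefore $R'/sR'$ is flat over $\mathcal O$ [EGA IV, 11.3.7]. It follows that $y'\in sR'$, so $y\in cR'$. This proves the claim, which gives $U\cap\mathcal O_E\subset R'$.

The residues of $U\cap\mathcal O_E$ form a finite-dimensional $k$-space. So there is an $N$ such that no nonzero element of this space is divisible by $\bar\psi^N$. The ring $B=\mathcal O[z]/(\psi^N)$ is finite free over $\mathcal O$ and is local henselian, with the same residue field as $R'$. By étaleness, $\mathcal O[z]\to B$ extends to a homomorphism $\lambda:R'\to B$. Modulo $\mathfrak m$, it is reduction modulo $\bar\psi^N$.

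Thus $\lambda$ maps each element of $U$ of value $0$ into $B\smallsetminus\mathfrak mB$. Since $E$ has value group $vK$, it induces a value-preserving $K$-linear embedding $U\to B\otimes K\cong K^{N'}$, where the value of a vector is the least value of its coordinates. Every subspace of $K^{N'}$ has a basis in $\mathcal O^{N'}$ that is independent modulo $\mathfrak m$, by Gaussian elimination with pivots of least value. Pull such a basis back to $U$. ∎

**Lemma 2.** *Let $\kappa/\kappa_0$ be an extension of infinite fields of degree $qh$. Given finitely many $\kappa_0$-subspaces $T\subset\kappa$ of dimension at most $h$, there are $u_1,\dots,u_q\in\kappa^\times$ such that $u_1T+\dots+u_qT$ is a direct sum for each of them.*

*Proof.* Suppose $u_1,\dots,u_l$ have been chosen, with $l<q$. Fix $T\ne0$ and put $T'=u_1T+\dots+u_lT$. If $uT\cap T'\ne0$, then $u=y/x$ with $y\in T'$ and $x\in T$. We may assume that one coordinate of $x$, in a fixed basis of $T$, equals $1$. The coordinates of $u$ are then rational functions of $\dim T'+\dim T-1<qh$ parameters.

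So these $u$ lie in a proper Zariski closed subset of $\kappa\cong\kappa_0^{qh}$. Since $\kappa_0$ is infinite, we can choose $u_{l+1}\neq0$ outside these finitely many subsets. ∎

Now let $F/K$ be a function field in one variable, and let $t\in F$ be transcendental over $K$. Let $w_1,\dots,w_s$ be all the extensions to $F$ of the Gauss valuation of $K(t)$, with values in $\Gamma=vK\otimes\mathbb Q$. Let $F_i$ be the henselization of $(F,w_i)$ and $\kappa_i$ its residue field. Put
$$n_i=[F_i:K(t)^h],\qquad f_i=[\kappa_i:k(\bar t)],\qquad m_i=n_i/f_i .$$
The fundamental inequality and the decomposition $F\otimes_{K(t)}K(t)^h=\prod F_i$ give
$$m_i\ge e_{w_i}\ge1,\qquad \sum_i m_if_i=[F:K(t)].\tag{1}$$

Fix $\beta_1,\dots,\beta_s\in\Gamma$ and put $\nu_i=w_i+\beta_i$. For $\gamma\in\Gamma$ let
$$G_{i,\gamma}=\{x\in F_i:\nu_i(x)\ge\gamma\}\big/\{x\in F_i:\nu_i(x)>\gamma\}.$$
This is a $\kappa_i$-space of dimension at most one. For a finite-dimensional $K$-subspace $W\subset F$, put
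$$W_{i,\gamma}=\{x\in W:\ \nu_j(x)>\gamma\text{ for }j<i,\ \ \nu_j(x)\ge\gamma\text{ for }j\ge i\}.$$
Let $S_{i,\gamma}$ be the image of $W_{i,\gamma}$ in $G_{i,\gamma}$. It is a $k$-subspace.

**Proposition 3.** *If $h_1,\dots,h_s$ are positive integers with $\dim_kS_{i,\gamma}\le h_i$ for all $i$ and $\gamma$, then*
$$\dim_KW\le\sum_i m_ih_i.$$

*Proof.* Multiplication by $c\in K^\times$ identifies the pair $(G_{i,\gamma},S_{i,\gamma})$ with the pair for $\gamma+v(c)$. Since $w_iF/vK$ is finite, there are only finitely many nonzero pairs up to these identifications.

Let $q$ be a large common multiple of the $f_i$, and put $N_i=qh_i/f_i$. Embed $E=K(z)^h$ into $F_i$ by the valued $K$-embedding $\varphi_i$ with $\varphi_i(z)=t^{N_i}$. Then
$$[F_i:\varphi_i(E)]\le N_in_i=qm_ih_i,\qquad[\kappa_i:k(\bar t^{N_i})]=qh_i .$$

For $q$ large enough, all the multiplication maps
$$S_{i,\gamma}\otimes_kk(\bar t^{N_i})\longrightarrow G_{i,\gamma}\tag{2}$$
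are injective. To see this, choose a $k(\bar t)$-basis of $G_{i,\gamma}$ in which all elements of $S_{i,\gamma}$ have polynomial coordinates. It suffices that $N_i$ exceed their degrees, because $1,\bar t,\dots,\bar t^{N_i-1}$ are independent over $k(\bar t^{N_i})$.

Let $T_{i,\gamma}$ be the image of (2). By Lemma 2, there are elements $u_{i,1},\dots,u_{i,q}\in F_i$ of $w_i$-value $0$ such that $\sum_l\bar u_{i,l}T_{i,\gamma}$ is a direct sum for every $\gamma$. Regard $F_i$ as an $E$-space through $\varphi_i$. Define an $E$-linear map
$$\Phi:(W\otimes_KE)^q\longrightarrow\prod_iF_i$$
by sending $x\otimes a$ in the $l$-th summand to $(u_{i,l}\,\varphi_i(a)\,x)_i$.

We show that $\Phi$ is injective. By Lemma 1, a nonzero element of the source can be written as $(\sum_bx_{l,b}\otimes a_b)_l$, where the $a_b\in\mathcal O_E$ have $k$-independent residues and the $x_{l,b}\in W$ are not all zero. Let $\gamma=\min_{j,l,b}\nu_j(x_{l,b})$, and let $i$ be the least $j$ for which this minimum is attained.

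Every $x_{l,b}$ lies in $W_{i,\gamma}$, and the classes $[x_{l,b}]\in S_{i,\gamma}$ are not all zero. The $i$-th component of the image has class
$$\sum_l\bar u_{i,l}\sum_b\overline{\varphi_i(a_b)}\,[x_{l,b}]\in G_{i,\gamma}.$$
Some inner sum is nonzero, because (2) is injective. The total is then nonzero, because the sum over $l$ is direct.

Comparing dimensions over $E$ gives $q\dim_KW\le\sum_iqm_ih_i$. ∎

## 3. Proof of Theorem A

Keep the notation of §2, with $v$ still henselian. Write $\chi_i,\iota_i,\rho_i$ for the invariants of $\kappa_i/k$. Degrees of divisors and dimensions of Riemann–Roch spaces $L(\cdot)$ are taken over $K$ for $F$, and over $k$ for $\kappa_i$.

**Theorem 4.** *The following inequalities hold:*
$$\text{(a)}\quad\sum_im_i\rho_i\le\rho(F/K);\qquad\quad\text{(b)}\quad-m_j\chi_j+\sum_{i\ne j}m_i\rho_i\le-\chi(F/K)\ \text{ for every }j.$$

*Proof.* As in the classical genus inequalities [Ma, GMP], we reduce large Riemann–Roch spaces.

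**Step 1: a model.** Let $\mathcal X$ be the normalization in $F$ of $\mathbb P^1_{\mathcal O}$, with coordinate $t$. It is integral over $\mathbb P^1_{\mathcal O}$, but need not be finite over it. Let $\mathcal L$ be the pullback of $\mathcal O(1)$, and let $Y$ be the special fibre of $\mathcal X$.

The points $\eta_i$ above the generic point of $\mathbb P^1_k$ have the valuation rings of the $w_i$ as local rings. By going-down, $Y$ is the union of their closures $Y_i$. Let $C_i$ be the regular projective curve over $k$ with function field $\kappa_i$. It is the normalization of $\mathbb P^1_k$ in $\kappa_i$, so there is an integral surjective morphism $C_i\to Y_i$.

The fibre $Y$ is connected. Indeed, $\mathcal X$ is a filtered limit of integral schemes finite over $\mathbb P^1_{\mathcal O}$. These are connected and proper over a henselian local ring, so their special fibres are connected [SGA4, XII, 5.5]. Any idempotent on $Y$ descends to one of these fibres.

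Let $D$ be the pole divisor of $t$ in $F$, and let $D_i$ be the pole divisor of $\bar t$ on $C_i$. Thus $\deg D=[F:K(t)]$ and $\deg D_i=f_i$. We use the following observation.

$(*)$ *If $y\in L(nD)$ and $w_j(y)\ge0$ for all $j$, then $y$ is a global section of $\mathcal L^n$. Its pullback to $C_i$ is $\bar y\in L(nD_i)$.*

Indeed, $y$ is integral over $K[t]$ and over the Gauss valuation ring. Its minimal polynomial over $K(t)$ therefore has coefficients in their intersection $\mathcal O[t]$. Likewise $y/t^n$ is integral over $\mathcal O[1/t]$.

**Step 2: numbering the components.** For (a), choose a divisor $B$ of $F$ of degree $\iota(F/K)$. By Riemann–Roch, there are $N\ge1$ and $b\in F^\times$ such that $B'=NB+\operatorname{div}b$ is effective. Choose a point $Q$ in its support. The map $\mathcal X\to\operatorname{Spec}\mathcal O$ is closed, so the closure of $Q$ contains a closed point of $Y$. Call $Y_1$ a component through that point, and let $P_1\in C_1$ lie above the point.

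For (b), call $Y_1$ the component with the prescribed index $j$. Put $B=B'=0$, $N=1$ and $b=1$, and let $P_1$ be the zero divisor.

In both cases, connectedness lets us number the other components so that $Y_i$ meets $Y_1\cup\dots\cup Y_{i-1}$ for $i\ge2$. Let $P_i$ be a closed point of $C_i$ above a point of this intersection.

Replacing $(N,b)$ by $(eN,b^e)$ for a common multiple $e$ of the $e_{w_i}$, we may assume that $N\cdot w_iF\subset vK$ and $w_i(b)\in vK$ for all $i$. We will apply Proposition 3 with
$$\beta_i=w_i(b)/N,\qquad W=L(MD-B),\qquad M\gg0.$$

**Step 3: bounding $S_{i,\gamma}$.** We may assume that $\gamma=\nu_i(\pi)$ for some $\pi\in F^\times$, since otherwise $G_{i,\gamma}=0$. Then $N\gamma=v(c)$ for some $c\in K^\times$. Identify $G_{i,\gamma}$ with $\kappa_i$ by $x\mapsto\overline{x/\pi}$, and put $a=\overline{\pi^Nb/c}\in\kappa_i^\times$.

Let $x\in W_{i,\gamma}$ have nonzero image $\xi\in\kappa_i$, and put $y=x^Nb/c$. Then
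$$\operatorname{div}y+NMD\ge B',\qquad w_j(y)=N(\nu_j(x)-\gamma)\ge0\quad\text{for all }j,$$
and $w_j(y)>0$ for $j<i$. By $(*)$, $y$ is a section of $\mathcal L^{NM}$. Its zero locus is closed. It contains $\eta_j$ for $j<i$, and in case (a) it contains $Q$.

Hence the zero divisor of its pullback $\bar y=\xi^Na$ to $C_i$ is at least $P_i$:
$$N\operatorname{div}\xi+\operatorname{div}a+NMD_i\ge P_i.$$
Divide by $N$ and round coefficients up. This gives
$$S_{i,\gamma}\subset L(MD_i-A),\qquad A=\Big\lceil\frac{P_i-\operatorname{div}a}{N}\Big\rceil .$$
Now $\deg A\ge(\deg P_i)/N$. If $P_i\ne0$, then $A$ is a divisor of positive degree, so $\deg A\ge\iota_i$. Put $\iota_i'=\iota_i$ if $P_i\neq0$, and $\iota'_i=0$ otherwise. In all cases $\deg A\ge\iota_i'$.

By Riemann–Roch, once $d$ is large enough, every divisor $\Delta$ on $C_i$ of degree at most $d$ satisfies $\dim L(\Delta)\le d+\chi_i$. So for $M$ large, and for all $\gamma$,
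$$\dim_kS_{i,\gamma}\le h_i:=Mf_i-\iota'_i+\chi_i .$$

**Step 4: comparison.** Riemann's inequality and Proposition 3 give
$$M[F:K(t)]-\deg B+\chi(F/K)\le\dim_KW\le\sum_im_i(Mf_i-\iota_i'+\chi_i).$$
By (1), the terms in $M$ cancel. Thus
$$\sum_im_i(\iota'_i-\chi_i)\le\deg B-\chi(F/K),$$
which is (a) or (b), respectively. ∎

*Proof of Theorem A.* We first reduce to the henselian case. The extension $K^h/K$ is separable algebraic and $K$ is algebraically closed in $F$. So $F'=F\otimes_KK^h$ is a function field of genus $g$ with constant field $K^h$, and its index divides that of $F$. For each $w\in\Omega$, the field $F'$ embeds into the henselization of $(F,w)$. This extends $w$ to $F'$, compatibly with the valuation of $K^h$, without changing its value group or residue field. We may therefore assume that $v$ is henselian.

All summands in Theorem A are nonnegative, so it suffices to bound the sums over a finite subset of $\Omega$. The valuation rings of distinct members of $\Omega$ are incomparable, because each $wF/vK$ is torsion. By weak approximation [EP, Thm. 3.2.7], some $t\in F$ is a unit with transcendental residue at every member of the finite subset. The subset is then contained in the set $\{w_1,\dots,w_s\}$ attached to $t$.

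The second inequality now follows from Theorem 4(a) and (1).

For the first, write $g_i=g_{w_i}$ and $\varepsilon_i=\varepsilon_{w_i}$. Put $\mu_i=m_ir_i\ge1$, where $r_i$ is the degree over $k$ of the constant field of $\kappa_i$. Theorem 4(b) gives, for every $j$,
$$g-1\ge\mu_j(g_j-1)+\sum_{i\ne j}\mu_i(g_i+\varepsilon_i).\tag{3}$$
If some $g_j\ge1$, then (3) gives $\sum_i(g_i+\varepsilon_i)\le g+\varepsilon_j\le g+1$.

Otherwise all $g_i$ vanish. Put $n=\sum\varepsilon_i$; we may assume $n\ge2$. Among the $j$ with $\varepsilon_j=1$, choose one with $\mu_j$ least. Then (3) gives $g-1\ge(n-2)\mu_j\ge n-2$, so $n\le g+1$. ∎

## 4. Proof of Theorem B

We use three known results.

**(F1)** (Pfister, Becher–Van Geel [BV, Thm. 3.5].) For a real field $L$ and $r\ge0$, the following are equivalent:

* every finite nonreal extension of $L$ has level at most $2^r$;
* every finite real extension of $L$ has Pythagoras number less than $2^{r+1}$;
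* $p(L(X))\le2^{r+1}$.

**(F2)** (Bröcker [Br, Prop. 3.5].) A hereditarily pythagorean field has a henselian valuation whose residue field $k$ is hereditarily pythagorean with $|k^\times/k^{\times2}|\le4$.

**(F3)** ([BDGMZ, Cor. 1.5(b)].) If $K$ is henselian with residue field $k$ of characteristic different from $2$, and $p(k(X_1,X_2))\le4$, then $p(K(X_1,X_2))\le4$.

It remains to treat the residue fields in (F2). We do this with theta characteristics.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$ of characteristic $0$. Write $\bar C=C_{\bar k}$ and $G_k=\operatorname{Gal}(\bar k/k)$. There is an exact sequence, compatible with extension of $k$,
$$0\to\operatorname{Pic}C\to(\operatorname{Pic}\bar C)^{G_k}\xrightarrow{\ \delta_k\ }\operatorname{Br}k\to\operatorname{Br}k(C).\tag{4}$$
The space $V=(\operatorname{Pic}\bar C)[2]\cong\mathbb F_2^{2g}$ carries the nondegenerate Weil pairing $\langle\,,\rangle$. A *theta characteristic* is a class $\theta\in\operatorname{Pic}\bar C$ with $2\theta=\omega$, the canonical class. For such $\theta$ and $\alpha,\beta\in V$, the Riemann–Mumford relation [Mu] says
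$$h^0(\theta)+h^0(\theta+\alpha)+h^0(\theta+\beta)+h^0(\theta+\alpha+\beta)\equiv\langle\alpha,\beta\rangle\pmod 2.\tag{5}$$

Over a real closed field $R$, call a class $L\in\operatorname{Pic}\bar C$ *quaternionic* if it is $G_R$-invariant and $\delta_R(L)\ne0$. The next lemma belongs to the classical theory of real curves (compare [GH]). We include a proof.

**Lemma 5.** *Let $C$ be defined over a real closed field $R$, with $R(C)$ nonreal.*

1. *If $L$ is quaternionic, then $h^0(L)$ is even.*
2. *There is a quaternionic theta characteristic.*
3. *The subspace $\Lambda=(\operatorname{Pic}C)[2]$ of $V$ satisfies $\Lambda=\Lambda^\perp$.*

*Proof.* Let $\sigma$ generate $G_R$.

(1) An isomorphism $\sigma^*L\cong L$ gives an antilinear automorphism of $L$ whose square is a scalar $c\in R^\times$. If $c>0$, it can be rescaled to a descent datum, contradicting $\delta_R(L)\ne0$. So $c<0$. Then $H^0(L)$ is a module over the quaternion division algebra over $R$, and has even dimension over $R(\sqrt{-1})$.

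(2) Since $C(R)=\varnothing$, every closed point of $C$ is a pair of conjugate points of $\bar C$. Hence the group of degree zero classes is $\operatorname{Pic}^0C=(1+\sigma)\operatorname{Pic}^0\bar C$, which is divisible.

By the theorem of Witt and Pfister [Pf], $s(R(C))\le2$. So the quaternion algebra $(-1,-1)$ splits over $R(C)$, and by (4) there is a quaternionic class $L$. The class $\omega-L$ is also quaternionic. By (1) and Riemann–Roch, $\deg L\equiv g-1\pmod2$. After adding a multiple of a closed point, we may assume $\deg L=g-1$.

Now $\omega-2L$ has degree $0$ and is killed by $\delta_R$. So it equals $2L'$ for some $L'\in\operatorname{Pic}^0C$. The class $\theta=L+L'$ is a quaternionic theta characteristic.

(3) All classes in $\theta+\Lambda$ are quaternionic. By (1) and (5), $\Lambda\subset\Lambda^\perp$. It remains to show that $\dim\Lambda\ge g$.

Since $\sigma$ inverts roots of unity, it multiplies the Weil pairing on the rational $2$-adic Tate module by $-1$. Its two eigenspaces are therefore isotropic, and so both have dimension $g$. Thus $\operatorname{Pic}^0C$ contains $(1+\sigma)(\operatorname{Pic}\bar C)[2^\infty]\cong(\mathbb Q_2/\mathbb Z_2)^g$. ∎

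The key point is that one theta characteristic can be chosen quaternionic for two real closures at once.

**Proposition 6.** *Suppose that $G_k$ is topologically generated by two involutions $\sigma_1,\sigma_2$, possibly equal, and that $\operatorname{Br}k(\sqrt{-1})=0$. If $k(C)$ is nonreal, then $s(k(C))\le2$.*

*Proof.* The fixed field $R_j$ of $\sigma_j$ is real closed, and $R_1\cap R_2=k$. Lemma 5 over $R_j$ gives a quaternionic theta characteristic $\theta_j$ and a subspace $\Lambda_j=\Lambda_j^\perp$ of $V$.

Let $\lambda\in\Lambda_1\cap\Lambda_2$. Each of $\theta_1,\theta_2,\theta_1+\lambda,\theta_2+\lambda$ is quaternionic over $R_1$ or over $R_2$, so each has even $h^0$. By (5), $\langle\theta_2-\theta_1,\lambda\rangle=0$. Hence
$$\theta_2-\theta_1\in(\Lambda_1\cap\Lambda_2)^\perp=\Lambda_1+\Lambda_2 .$$
So there is a class $\theta\in(\theta_1+\Lambda_1)\cap(\theta_2+\Lambda_2)$. It is quaternionic over both $R_1$ and $R_2$. In particular it is fixed by $\sigma_1$ and $\sigma_2$, hence by $G_k$.

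The class $\delta_k(\theta)-(-1,-1)\in\operatorname{Br}k$ splits over $k(\sqrt{-1})$, so it equals $(-1,c)$ for some $c\in k^\times$. It also splits over $R_1$ and $R_2$, so $c$ is positive in both. Therefore $\sqrt c\in R_1\cap R_2=k$, and $\delta_k(\theta)=(-1,-1)$.

By (4), $(-1,-1)$ splits over $k(C)$. This means that $s(k(C))\le2$. ∎

*Proof of Theorem B.* Let $k$ be as in (F2), and put $A=G_{k(\sqrt{-1})}$. We recall the structure of $G_k$, due to Becker [Be, Ch. III].

By (F1) with $r=0$, every nonreal algebraic extension of $k$ contains $\sqrt{-1}$. So the fixed field of any $\sigma\in G_k\smallsetminus A$ is real, and the closed subgroup generated by $\sigma$ contains an involution. The centralizer of an involution in an absolute Galois group has order $2$. Hence every element of $G_k\smallsetminus A$ is an involution.

It follows that these elements act on $A$ by inversion, that $A$ is abelian, and that $|k^\times/k^{\times2}|=2|A/A^2|$. So the Sylow $2$-subgroup of $A$ is procyclic. It is torsion-free, hence trivial or isomorphic to $\mathbb Z_2$. In particular
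$$\operatorname{cd}_2k(\sqrt{-1})\le1.\tag{6}$$

Let $F_0/k$ be a nonreal function field in one variable, with constant field $\ell$. If $\ell$ is nonreal, then $s(F_0)=1$.

Otherwise, choose $\sigma\in G_\ell\smallsetminus A$ and a topological generator $a$ of the Sylow $2$-subgroup of $A\cap G_\ell$. The involutions $\sigma$ and $a\sigma$ topologically generate a Sylow $2$-subgroup of $G_\ell$. Its fixed field $k'$ is a union of odd degree extensions of $\ell$. By Springer's theorem, $F_0k'$ has the same level as $F_0$. The group $G_{k'(\sqrt{-1})}$ is trivial or $\mathbb Z_2$, so $\operatorname{Br}k'(\sqrt{-1})=0$. Proposition 6 now gives $s(F_0)\le2$.

By (F1) applied to $k(X_1)$, we get $p(k(X_1,X_2))\le4$. By (F3), $p(K(X_1,X_2))\le4$.

Now apply (F1) to $K(X_1)$. A real function field $F/K$ in one variable has $p(F)\le3$. A nonreal one has $s(F)\le2$, and hence $p(F)\le s(F)+1\le3$.

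Finally, the Motzkin polynomial is a sum of squares in $\mathbb Q(X_1,X_2)$, but not a sum of three squares in $\mathbb R(X_1,X_2)$ [CEP]. By Tarski's principle, the latter remains true with $\mathbb R$ replaced by a real closure of $K$. So $p(K(X_1,X_2))=4$. ∎

## 5. Proof of Theorem C

Following Benoist [Ben], who builds on work of Saito and Sato, we remove a divisor from a model and use affine vanishing on the special fibre. The new step is to keep a singular model whose special fibre has dimension $d$, and to obtain transversality from generic base change. Cohomology is étale cohomology with coefficients $\mathbb Z/2$.

Let $F/K$ be nonreal of transcendence degree at most $d$. Write $1+x_1^2+\dots+x_N^2=0$ in $F$. To bound $s(F)$, we may assume $F=K(x_1,\dots,x_N)$. Since $\operatorname{char}k=0$ and the valuation ring $\mathcal O$ is henselian, we may lift $k$ to a subfield of $\mathcal O$.

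**Step 1: a model.** Let $J\subset\mathcal O[T_0,\dots,T_N]$ be the ideal generated by the forms vanishing at $x=(1:x_1:\dots:x_N)$. The graded pieces of $\mathcal O[T]/J$ are finitely generated and torsion-free, hence free. So the special fibre $Y\subset\mathbb P^N_k$ of $\operatorname{Proj}\mathcal O[T]/J$ has the same Hilbert polynomial as the generic fibre. Thus $\dim Y\le d$. Since $\sum T_j^2\in J$, no point of $Y$ has a real residue field.

Choose finitely many forms in $J$ whose reductions define $Y$. Their coefficients generate a finitely generated $k$-algebra $A\subset\mathcal O$. The forms define a closed subscheme $Z\subset\mathbb P^N_A$ with $x\in Z(F)$. The ideal $\mathfrak p=A\cap\mathfrak m$ satisfies $A/\mathfrak p=k$, and the fibre of $Z$ over $\mathfrak p$ is $Y$.

**Step 2: a transversal hyperplane.** For a hyperplane $H\subset\mathbb P^N_k$, let $j:Z^\circ\to Z$ and $j':Y^\circ\to Y$ be the complements of its preimages. We claim that, for general $H$, the base change map
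$$(Rj_*\mathbb Z/2)|_Y\longrightarrow Rj'_*\mathbb Z/2\tag{7}$$
is an isomorphism.

Let $P$ be the dual projective space over $k$. Let $u$ and $u'$ be the inclusions of the complements of the incidence divisors in $Z\times_kP$ and $Y\times_kP$. Over $Z$, the incidence divisor is a hyperplane subbundle of a projective bundle. By relative purity for smooth pairs [SGA4, XVI, §3], the formation of $Ru_*\mathbb Z/2$ commutes with base change on $Z$. Thus
$$(Ru_*\mathbb Z/2)|_{Y\times P}\cong Ru'_*\mathbb Z/2 .$$
By Deligne's generic base change theorem [SGA4½, Th. finitude, 1.9], there is a dense open $P_0\subset P$ over which both $Ru_*\mathbb Z/2$ and $Ru'_*\mathbb Z/2$ commute with every base change on $P_0$. Restricting the displayed isomorphism to the fibre over $H\in P_0(k)$ proves (7).

Since $k$ is infinite, we can choose $H\in P_0(k)$ not passing through $x$.

**Step 3: vanishing.** Let $S$ be the spectrum of the henselization of $A_{\mathfrak p}$. The functor $Rj_*$ commutes with the pro-étale base change to $S$. Proper base change over a henselian local ring [SGA4, XII, 5.5], together with (7), gives
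$$H^q(Z^\circ_S,\mathbb Z/2)=H^q(Z_S,Rj_*\mathbb Z/2)\cong H^q(Y,Rj'_*\mathbb Z/2)=H^q(Y^\circ,\mathbb Z/2).$$

The scheme $Y^\circ$ is affine of dimension at most $d$. By Artin's vanishing theorem [SGA4, XIV, 3.2] and the Hochschild–Serre spectral sequence, $\operatorname{cd}_2Y^\circ_{k(\sqrt{-1})}\le d+c$. For a $k$-variety with no real residue field, such a bound descends from $k(\sqrt{-1})$ to $k$ [Sch, Cor. 7.21]. Hence
$$H^{d+c+1}(Z_S^\circ,\mathbb Z/2)=0.$$

Since $\mathcal O$ is henselian, the local map $A_{\mathfrak p}\to\mathcal O$ extends to the henselization. So $x$ defines an $F$-point of $Z^\circ_S$. Pulling back along it, the cup power $(-1)^{\cup(d+c+1)}$ vanishes in $H^{d+c+1}(F,\mathbb Z/2)$. By the Milnor conjecture, proved by Voevodsky, this is equivalent to $s(F)\le2^{d+c}$ (see [Ben, Prop. 2.1]).

Applying (F1) to the real field $K(X_1,\dots,X_{n-1})$ gives $p(K(X_1,\dots,X_n))\le2^{n+c}$. If $K$ is hereditarily pythagorean, then (F2) and (6) allow us to take $c=1$. ∎

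## References

[BDGMZ] K. J. Becher, N. Daans, D. Grimm, G. Manzano-Flores, M. Zaninelli, *Sums of squares in function fields over a henselian valued field*, arXiv:2302.11425, version of September 2026.

[Be] E. Becker, *Hereditarily-Pythagorean fields and orderings of higher level*, IMPA, 1978.

[Ben] O. Benoist, *Sums of squares in function fields over Henselian local fields*, Math. Ann. 376 (2020).

[BGM] K. J. Becher, P. Gupta, S. C. Mishra, *A ruled residue theorem for function fields of elliptic curves*, arXiv:2303.02100.

[BGr] K. J. Becher, D. Grimm, *Nonsplit conics in the reduction of an arithmetic curve*, arXiv:2005.11855.

[BGu] K. J. Becher, P. Gupta, *A ruled residue theorem for function fields of conics*, arXiv:1910.00479.

[BGV] K. J. Becher, D. Grimm, J. Van Geel, *Sums of squares in algebraic function fields over a complete discretely valued field*, Pacific J. Math. 267 (2014).

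[Br] L. Bröcker, *Characterization of fans and hereditarily Pythagorean fields*, Math. Z. 151 (1976).

[BV] K. J. Becher, J. Van Geel, *Sums of squares in function fields of hyperelliptic curves*, Math. Z. 261 (2009).

[CEP] J. W. S. Cassels, W. J. Ellison, A. Pfister, *On sums of squares and on elliptic curves over function fields*, J. Number Theory 3 (1971).

[Du] A. Dutta, *A ruled residue theorem for algebraic function fields of curves of prime degree*, arXiv:2305.19117.

[EGA IV] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique IV*, Publ. Math. IHÉS, 1964–67.

[EP] A. J. Engler, A. Prestel, *Valued Fields*, Springer, 2005.

[GH] B. Gross, J. Harris, *Real algebraic curves*, Ann. Sci. ÉNS 14 (1981).

[GM] D. Grimm, G. Manzano-Flores, *Arithmetic genus inequalities with an application to sums of squares*, arXiv:2501.03369.

[GMP] B. Green, M. Matignon, F. Pop, *On valued function fields I*, Manuscripta Math. 65 (1989).

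[GuM] P. Gupta, S. C. Mishra, *A ruled residue theorem for function fields of hyperelliptic curves*, arXiv:2507.10365.

[Ma] M. Matignon, *Genre et genre résiduel des corps de fonctions valués*, Manuscripta Math. 58 (1987).

[Mu] D. Mumford, *Theta characteristics of an algebraic curve*, Ann. Sci. ÉNS 4 (1971).

[Oh] J. Ohm, *The ruled residue theorem for simple transcendental extensions of valued fields*, Proc. Amer. Math. Soc. 89 (1983).

[Pf] A. Pfister, *Zur Darstellung definiter Funktionen als Summe von Quadraten*, Invent. Math. 4 (1967).

[Sch] C. Scheiderer, *Real and Étale Cohomology*, Lecture Notes in Math. 1588, Springer, 1994.

[SGA4] M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Tome 3, Lecture Notes in Math. 305, Springer, 1973.

[SGA4½] P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569, Springer, 1977.
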